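\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Analyticity of blow-up surfaces for semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a real-analytic solution of $\Box u=|u|^{p-1}u$, $p>1$, or of
$\Box u=e^u$, in any dimension. We prove that its blow-up surface is
real-analytic near every point of ODE-type blow-up, and that $u$ is given
there by a convergent series of Kichenassamy--Littman type. For powers, this
covers every non-characteristic point in one space dimension, and every
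non-characteristic point of a nonnegative solution in dimensions two and three
if $p$ is subconformal. The main step is to show that the radius of
analyticity becomes large compared with the time left before blow-up.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq1$ and $\Box=\pa_t^2-\Delta$. Let $u$ solve a Cauchy problem for
\begin{equation}\label{eq:u}
\Box u=f(u)
\end{equation}
in $\Omega=\{0<t<T(x)\}\subset\RR^{1+n}$, where $T$ is $1$-Lipschitz and
$\Omega$ is the largest set of this form on which the solution exists. The
graph of $T$ is the \emph{blow-up surface}. A point $x_0$ is
\emph{non-characteristic} if $T(x)\geq T(x_0)-\theta|x-x_0|$ near $x_0$ for
some $\theta<1$. We ask whether $T$ is analytic when $u$ is analytic in
$\Omega$.

We treat three nonlinearities together, by means of a parameter $\lambda>0$
and an unknown $v>0$:
\[
\begin{array}{lll}
f=|u|^{p-1}u,\ p>1:&\lambda=\frac{p+1}{p-1},&
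   u=[\lambda(\lambda-1)]^{1/(p-1)}\,v^{1-\lambda};\\[3pt]
f=e^u:&\lambda=1,&u=\ln(2/v^2);\\[3pt]
f=-u^{-q},\ q>1:&\lambda=\frac{q-1}{q+1},&
   u=[\lambda(1-\lambda)]^{-1/(q+1)}\,v^{1-\lambda}.
\end{array}
\]
In the first case $v$ is defined where $u>0$. In the third, solutions are
positive and become singular by reaching $0$. In each case \eqref{eq:u}
becomes
\begin{equation}\label{eq:v}
v\,\Box v=\lambda\,(v_t^2-|\nabla v|^2-1).
\end{equation}
The Lorentz transforms $(a\cdot x-t)/\sqrt{1-|a|^2}$, $|a|<1$, of the solution
$-t$ will be called \emph{plane solutions}. We put $m=2\lambda$ and
\[
\xi(s)=s^m\ln s\ \text{ if $m$ is an integer},\qquad
\xi(s)=s^m\ \text{ otherwise}.
\]

\begin{theorem}\label{th:main}
Let $u$ be real-analytic in $\Omega$, and $t_0=T(x_0)$. Assume that $v$ is
defined on a cone $K=\{t_1\leq t<t_0,\ |x-x_0|\leq t_0-t\}\subset\Omega$, and
that
\begin{itemize}
\item[(a)] $C^{-1}(t_0-t)\leq v\leq C(t_0-t)$ on $K$;
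\item[(b)] for some sequence $r_i\to0$, $v(t_0+r_it,x_0+r_ix)/r_i$ converges
pointwise on $\{|x|<-t\}$ to a plane solution.
\end{itemize}
Then $T$ is real-analytic near $x_0$, with $|\nabla T|<1$. Moreover, in
$\Omega$ near $(t_0,x_0)$,
\begin{equation}\label{eq:series}
v=d\,V\bigl(x,d,\xi(d)\bigr),\qquad d=T(x)-t,
\end{equation}
where $V$ is holomorphic near $(x_0,0,0)$ and
$V(x,0,0)=(1-|\nabla T|^2)^{-1/2}$.

If $f=|u|^{p-1}u$ and $p$ is subconformal, that is, $(n-1)p<n+3$, then
\textup{(a)} alone suffices.
\end{theorem}

In low dimensions, no assumption on the blow-up rate is needed. Following
Merle and Zaag \cite{MZ15}, let $\mathcal R_0$ be the set of
non-characteristic points at which $u$ or $-u$ converges to the profile given
by a plane solution, in the weighted energy space of similarity variables.

\begin{theorem}\label{th:low}
Let $f=|u|^{p-1}u$, with $n\leq3$ and $p$ subconformal. Let $u$ have data in
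uniformly local $H^1\times L^2$ and be real-analytic in $\Omega$. Let $x_0$ be
non-characteristic. The conclusions of Theorem \ref{th:main} hold for $u$ or
$-u$ in each of the following cases:
\[
\textup{(i)}\ n=1;\qquad\textup{(ii)}\ u\geq0;\qquad
\textup{(iii)}\ x_0\in\mathcal R_0 .
\]
\end{theorem}

\begin{remark}
Caffarelli and Friedman \cite{CF85,CF86} proved that $T$ is $C^1$ for $n\leq3$,
under positivity and monotonicity conditions on the data. For pure powers
their proof establishes (a) and (b), so that Theorem \ref{th:main} applies to
their analytic solutions, for every $p>1$. Merle and Zaag proved that $T$ is
$C^1$ on the non-characteristic set if $n=1$ \cite{MZ08}, and on
$\mathcal R_0$ if $p$ is subconformal \cite{MZ15}. Nouaili \cite{No} improved
the first result to $C^{1,\alpha}$. Higher Sobolev regularity of $T$ is known
for perturbations of given ODE-type solutions, by Kichenassamy \cite{K96} for
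the exponential and by Kadar and Li \cite{KaL} for all powers and dimensions.
We know of no earlier proof that the blow-up surface of a general solution
inherits analyticity, apart from the explicitly solvable case $f=e^u$, $n=1$.
\end{remark}

\begin{remark}
Kichenassamy and Littman \cite{KL} constructed convergent singular series which
blow up on a \emph{prescribed} analytic spacelike surface; see also
\cite{K07}. Theorem \ref{th:main} is the converse: such series describe every
ODE-type singularity of an analytic solution. Conditions (a) and (b) are
necessary for \eqref{eq:series}. They hold for open sets of data, for all $n$
and $p$ \cite{Os,KaL}. Condition (b) cannot be dropped in general: for $p=3$
and $n\geq5$, the explicit self-similar solution of \cite{GS} satisfies (a) but
not (b).
\end{remark}

\begin{remark}
A smooth solution with analytic data is analytic in $\Omega$ if $f$ is analytic
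on its range, by a theorem of Alinhac and M\'etivier \cite{AM}. For powers this
applies if $p$ is an odd integer or if $u>0$. That theorem gives no information
on the blow-up surface itself.
\end{remark}

\begin{remark}
For $n=1$, characteristic points are isolated \cite{MZ12b}, and there are none
if $u\geq0$ \cite{MZ12a}. The blow-up curve of an analytic solution is
therefore analytic off a discrete set, and everywhere if $u\geq0$. Also, minima
of $T$ are non-characteristic. Hence, in cases (i) and (ii), the set of first
blow-up points is a real-analytic set; for $n=1$ it is discrete or the whole
line. With $C^\infty$ data on the line, it can be any compact set \cite{KV}.
\end{remark}

The proof uses $s=v$ as an independent variable, as in the partial hodograph
method of Kinderlehrer and Nirenberg \cite{KN}. Write $\tau=t_0-t=H(s,x)$, and
set
\[
P=\nabla_xH,\qquad N=H_s,\qquad w=v_t^2-|\nabla v|^2-1 .
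\]
Then $v_\tau=1/N$ and $\nabla v=-P/N$, so that
$N=[(1-P\cdot P)/(1+w)]^{1/2}$. The operators $\pa_\tau$ and $\nabla$ become
$N^{-1}\pa_s$ and $\nabla-(P/N)\pa_s$, whence $\Box v=\frac12w_s+\dv(P/N)$.
Equation \eqref{eq:v} thus turns into the Fuchsian system
\[
P_s=\nabla N,\qquad w_s-\frac ms\,w=-2\dv(P/N).
\]
With $Z=(P,w)$ and $\Pi Z=(0,w)$, it reads
\begin{equation}\label{eq:Z}
s\,\pa_sZ-m\Pi Z=s\sum_{\nu=1}^n\pa_\nu\bigl(A_\nu(Z)\bigr),
\end{equation}
where the $A_\nu$ are holomorphic near $0\in\CC^{n+1}$, and real for real $Z$.

Section 2 lists the steps of the argument. They are carried out in sections 3
to 7.

\section{Outline of the proof}

We denote by $B_r\subset\RR^n$ and $\BB_r\subset\CC^n$ the open balls of radius
$r$ about $0$. We take $x_0=0$ and use the variables $(\tau,x)$. Equation
\eqref{eq:v} is invariant under the dilations
\[
v_r(\tau,x)=v(r\tau,rx)/r
\]
and under Lorentz transformations. The latter preserve the class of subgraphs
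of $1$-Lipschitz functions. They also preserve the cone $\{|x|\leq\tau\}$, on
which they change $\tau$ by a bounded factor. We may therefore assume that
$K=\{0<\tau\leq1,\ |x|\leq\tau\}$ and, when (b) holds, that the limit in (b) is
$\tau$.

We begin with bounds in the real domain (section 3).

\begin{theorem}\label{th:real}
If \textup{(a)} holds, then $|\pa_{\tau,x}^\beta v|\leq C_\beta\tau^{1-|\beta|}$
on $K$ for every $\beta$.
\end{theorem}

Next, we follow the radius of analyticity from one dyadic scale to the next
(section 4).

\begin{theorem}\label{th:radius}
If \textup{(a)} and \textup{(b)} hold, there is a sequence $v^i$ of dilates of
$v$ with the following property. For every $R$, the Cauchy data
$(v^i,v^i_\tau)(1,\cdot)$ extend holomorphically from $B_1$ to $\BB_R$ for large
$i$, and tend to $(1,1)$ uniformly on $\BB_R$.
\end{theorem}

A large radius allows us to solve \eqref{eq:Z} all the way from $s=1$ to $s=0$,
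and to identify the solution there (section 5).

\begin{theorem}\label{th:forward}
There are $\varepsilon_0>0$ and $R_0>2$ with the following property. If $Z^*$ is
holomorphic on $\BB_{R_0}$ and $|Z^*|\leq\varepsilon\leq\varepsilon_0$, then
\eqref{eq:Z} has a smooth solution $Z(s,z)$ on $(0,2)\times\BB_2$, holomorphic
in $z$, with $Z(1,\cdot)=Z^*$ and $|Z|\leq2^{m+1}\varepsilon$. It is real for
real $z$ if $Z^*$ is.
\end{theorem}

\begin{theorem}\label{th:exp}
For small $s>0$ and small $z$, this solution equals $\mathcal Z(z,s,\xi(s))$,
where $\mathcal Z$ is holomorphic near $0\in\CC^{n+2}$ and
$\Pi\mathcal Z(z,0,0)=0$. If $Z^*$ is real for real $z$, then $\mathcal Z$ has
real Taylor coefficients.
\end{theorem}

Inverting the hodograph transformation (section 6) then proves Theorem
\ref{th:main} under (a) and (b). The last assertion of Theorem \ref{th:main},
and Theorem \ref{th:low}, follow from two further results (section 7).

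\begin{theorem}\label{th:ab}
If $f=|u|^{p-1}u$ and $p$ is subconformal, then \textup{(a)} implies
\textup{(b)}.
\end{theorem}

\begin{theorem}\label{th:a}
In each case of Theorem \ref{th:low}, $u$ or $-u$ satisfies \textup{(a)} for
$t_1$ close to $t_0$.
\end{theorem}

\section{Scaled energy estimates}

Let $G(v)=\int_1^v\sigma^{-\lambda}\,d\sigma$ and $U_j=G(v_{2^{-j}})$ for
$j\geq0$. Each $U_j$ is analytic near
\[
\Sigma=\{\tfrac12\leq\tau\leq1,\ |x|\leq\tau\}.
\]
By \eqref{eq:v} and the identity $G(2v)=2^{1-\lambda}G(v)+G(2)$,
\begin{equation}\label{eq:U}
\Box U_j=F(U_j),\qquad
U_{j+1}(\tau,x)=2^{1-\lambda}U_j(\tau/2,x/2)+G(2).
\end{equation}
Here $F(G(v))=-\lambda v^{-\lambda-1}$, so $F$ is analytic on the open interval
$G((0,\infty))$. By (a), all the $U_j$ map $\Sigma$ into one compact subinterval
$J$.

\begin{proof}[Proof of Theorem \ref{th:real}]
Fix an integer $k\geq1$ with $k+\lambda>n/2$, and let
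\[
E_j(\tau)^2=\sum_{|\alpha|=k}\int_{B_\tau}
\bigl(|\pa_x^\alpha\pa_\tau U_j|^2+|\pa_x^\alpha\nabla U_j|^2\bigr)\,dx .
\]
Moser's inequality gives
$\|F(U_j)\|_{H^k(B_\tau)}\leq C(1+\|U_j\|_{H^k(B_\tau)})$. Since $U_j$ is bounded
and $E_j$ controls its $x$-derivatives of order $k+1$, interpolation yields, for
every $\eta\in(0,1)$,
\begin{equation}\label{eq:source}
\sum_{|\alpha|=k}\|\pa_x^\alpha F(U_j)\|_{L^2(B_\tau)}\leq\eta E_j(\tau)+C_\eta ,
\end{equation}
uniformly in $j$ and $\tau\in[\frac12,1]$. The energy inequality on $\Sigma$ now
gives $E_j(\tau)\leq E_j(1)+\int_\tau^1(\eta E_j+C_\eta)$. Together with
\eqref{eq:U}, this shows that
\begin{equation}\label{eq:dyadic}
\sup_\tau E_j(\tau)\leq\frac{E_j(1)+C_\eta}{1-\eta},\qquad
E_{j+1}(1)=2^{n/2-\lambda-k}E_j(\tfrac12).
\end{equation}
Choosing $\eta$ with $2^{n/2-\lambda-k}<1-\eta$, we find that $E_j(\tau)$ is
bounded independently of $j$ and $\tau$.

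As $k$ is arbitrarily large, every $\pa_x^\alpha U_j$ is bounded on $\Sigma$
uniformly in $j$. So is $\pa_\tau^2U_j$, by the equation. Interpolation in $\tau$
bounds $\pa_\tau U_j$ for $|x|\leq\frac12$. The bound on $E_j$ then controls
$\pa_\tau U_j$ in $H^k(B_\tau)$, again for every large $k$. The equation gives
the remaining derivatives. Thus $v_{2^{-j}}$ is bounded in every $C^k(\Sigma)$,
which is the assertion.
\end{proof}

\section{Scaled estimates in the complex domain}

We treat translations in $x$ as holomorphic parameters, a device familiar from
parabolic equations \cite{An}. At each dyadic step the rescaling doubles the
radius of analyticity, but the norm may grow by a constant factor. We recover
this factor by giving up a quarter of the radius.

Fix an integer $k>n/2+1$. Let $X=H^{k+1}(B_1)\times H^k(B_1)$, with complex
values, and $W_j=(U_j,\pa_\tau U_j)(1,\cdot)$. If $W_j$ extends holomorphically
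from $B_1$ to the convex set $B_1+\BB_\rho$, let
\[
M_j(\rho)=\sup_{z\in\BB_\rho}\|W_j(\cdot+z)-W_j\|_X .
\]
Otherwise let $M_j(\rho)=\infty$.

\begin{lemma}\label{lem:step}
There are $\delta>0$ and $C_*$, independent of $j$ and $\rho$, such that
$M_j(\rho)\leq\delta$ implies $M_{j+1}(2\rho)\leq C_*\delta$.
\end{lemma}

\begin{proof}
For $Y\in X$, consider the problem
\[
\Box\psi=F(U_j+\psi)-F(U_j)\ \text{ in }\Sigma,\qquad
(\psi,\psi_\tau)(1,\cdot)=Y .
\]
The function $F$ is holomorphic near $J$, the space $H^k(B_\tau)$ is an algebra,
and $U_j$ is bounded in $C^k(\Sigma)$. The right-hand side is therefore a
holomorphic and Lipschitz function of $\psi$ on a ball about $0$ in
$H^k(B_\tau)$, with radius and Lipschitz constant independent of $j$ and $\tau$.
By the linear energy estimate and Gronwall's lemma, there is $\delta>0$ such
that for $\|Y\|_X<2\delta$ the Picard iterates stay in this ball, satisfy
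$\|(\psi,\psi_\tau)(\tau)\|_{H^{k+1}\times H^k(B_\tau)}\leq C\|Y\|_X$, and
converge uniformly. Hence
\[
\mathcal S_j(Y)=\bigl(2^{1-\lambda}\psi,\ 2^{-\lambda}\psi_\tau\bigr)
(\tfrac12,\cdot/2)\in X
\]
is holomorphic in $Y$, and $\|\mathcal S_j(Y)\|_X\leq C_*\|Y\|_X$.

Assume $M_j(\rho)\leq\delta$. The map $Y(z)=W_j(\cdot+z)-W_j$ from $\BB_\rho$ to
$X$ is bounded and its point values are holomorphic, so it is holomorphic. The
same is then true of
\[
\Phi(z)=W_{j+1}+\mathcal S_j\bigl(Y(z/2)\bigr),\qquad z\in\BB_{2\rho}.
\]
For small real $z$, the solution with data $Y(z/2)$ is
$U_j(\tau,x+z/2)-U_j(\tau,x)$, because $U_j$ is an analytic solution near
$\Sigma$. By \eqref{eq:U}, $\Phi(z)(x)=W_{j+1}(x+z)$ for such $z$. The relations
$\pa_{z_\nu}\Phi=\pa_{x_\nu}\Phi$ thus hold for small real $z$, and hence on
$\BB_{2\rho}$. It follows that $\Phi(z)(x)$ is constant on each of the convex
sets $\{(x,z)\in B_1\times\BB_{2\rho}:x+z=\zeta\}$. It therefore defines a
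holomorphic extension of $W_{j+1}$ to $B_1+\BB_{2\rho}$, with the stated bound.
\end{proof}

The next lemma is a form of the classical two-constants inequality. Its
constants are uniform as $\rho\to0$.

\begin{lemma}\label{lem:interp}
Given $\eta>0$ and $R\geq1$, there is $C$ such that, if $0<\rho\leq R$ and $g$ is
holomorphic on $B_1+\BB_\rho$, then
\[
\sup_{|z|<3\rho/4}\|g(\cdot+z)-g\|_{L^2(B_1)}\leq
\eta\sup_{|z|<\rho}\|g(\cdot+z)-g\|_{L^2(B_1)}+C\rho\sup_{B_1}|\nabla g| .
\]
\end{lemma}

\begin{proof}
For $x\in\overline{B_1}$, let $D_x$ be the real ball $(B_1-x)/(4R)$, which lies
in $\BB_{1/2}$. We claim that there is $C$ such that, for all $x$ and all $h$
holomorphic on $\BB_1$,
\[
\sup_{\BB_{3/4}}|h|\leq\eta\Bigl(\frac1{|\BB_1|}\int_{\BB_1}|h|^2\Bigr)^{1/2}
+C\sup_{D_x}|h| .
\]
If not, there are $x_i\to x$ and functions $h_i$, bounded in $L^2(\BB_1)$, with
$\sup_{\BB_{3/4}}|h_i|=1$ and $\sup_{D_{x_i}}|h_i|\to0$. Montel's theorem yields
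a nonzero holomorphic function vanishing on $D_x$, which is impossible.

Apply the claim to $h(\zeta)=g(x+\rho\zeta)-g(x)$, $x\in B_1$. By convexity
$x+\rho D_x\subset B_1$, so $\sup_{D_x}|h|\leq\rho\sup_{B_1}|\nabla g|$. It
remains to take the $L^2$ norm in $x$ and use Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:radius}]
Let $\omega_j=\|\nabla_xU_j\|_{C^{k+1}(\Sigma)}$. Apply Lemma \ref{lem:step},
and then Lemma \ref{lem:interp}, with radius $2\rho$, to each derivative of
$W_{j+1}$ occurring in the norm of $X$. Taking $\eta$ small in terms of $C_*$,
$k$ and $n$, we obtain for every $R$ a constant $C_R$ such that
\begin{equation}\label{eq:growth}
\rho\leq R,\quad M_j(\rho)\leq\delta\quad\Longrightarrow\quad
M_{j+1}(3\rho/2)\leq\delta/2+C_R\,\rho\,\omega_{j+1}.
\end{equation}

By Theorem \ref{th:real}, the $\omega_j$ are bounded. Since $W_0$ is analytic
near $\overline{B_1}$, we can choose $\rho_0\in(0,1]$ with
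$M_0(\rho_0)\leq\delta$ and $C_1\rho_0\sup_j\omega_j\leq\delta/2$. By
\eqref{eq:growth} and induction,
\[
M_j(\rho_0)\leq\delta\quad\text{for all }j .
\]

We now use (b). By Theorem \ref{th:real}, $v_{r_i}\to\tau$ with all derivatives,
uniformly on compact subsets of $\{\tau>0,\ |x|\leq\tau\}$. Choose $j_i$ with
$r_i/2<2^{-j_i}\leq r_i$. For every fixed $l\geq0$ we then have
$U_{j_i-l}\to G(\tau)$ in $C^\infty(\Sigma)$, so that $\omega_{j_i-l}\to0$.

Given an integer $l\geq1$, let $R=(3/2)^l\rho_0$. Starting from
$M_{j_i-l}(\rho_0)\leq\delta$ and applying \eqref{eq:growth} $l$ times, we get
$M_{j_i}(R)\leq\delta$ for large $i$. By the Sobolev embedding, the $W_{j_i}$ are
then uniformly bounded on $\BB_R$. They tend to $(0,1)$ on $B_1$, hence locally
uniformly on $\BB_R$ by Vitali's theorem. Since $l$ is arbitrary and $G$ is
biholomorphic near $1$, the functions $v^i=v_{2^{-j_i}}$ have the required
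property.
\end{proof}

\section{Solution of the Fuchsian system up to $s=0$}

We use Nagumo's norms \cite{Na}. For $g$ holomorphic on a ball $\BB_r$ and
$\mu\geq0$, let $|g|_\mu=\sup_{\BB_r}(r-|z|)^\mu|g(z)|$. For vectors we take the
maximum over the components. Cauchy's inequality on discs of radius
$(r-|z|)/(\mu+1)$ gives the second of the estimates
\begin{equation}\label{eq:nagumo}
|gh|_{\mu+\mu'}\leq|g|_\mu|h|_{\mu'},\qquad
|\pa_\nu g|_{\mu+1}\leq e(\mu+1)|g|_\mu .
\end{equation}
Note that \eqref{eq:Z} can be written
$\pa_s(s^{-m\Pi}Z)=s^{-m\Pi}\sum_\nu\pa_\nu(A_\nu(Z))$. The difference $Y$ of two
small solutions therefore satisfies
\begin{equation}\label{eq:diff}
\pa_s(s^{-m\Pi}Y)=s^{-m\Pi}\sum_\nu\pa_\nu(Q_\nu Y),
\end{equation}
where the matrices $Q_\nu(s,z)$ are bounded, and holomorphic in $z$.

\begin{lemma}\label{lem:unique}
Let $Y$ and $Q_\nu$ be bounded, continuous, and holomorphic in $z\in\BB_r$.
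Suppose that
\[
Y(s)=\int_{s_0}^s\kappa(s,\sigma)\sum_\nu\pa_\nu(Q_\nu Y)(\sigma)\,d\sigma
\]
with a bounded matrix $\kappa$ independent of $z$. Then $Y=0$ for $s$ near $s_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:nagumo} and induction, $|Y(s)|_j\leq(C|s-s_0|)^j\sup|Y|$ for all
$j$. If $C|s-s_0|<r$, then $Y(s,\cdot)$ vanishes near $0$, hence on $\BB_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:forward}]
Write $A_\nu(Z)-A_\nu(0)=\sum_{\gamma\neq0}a_{\nu\gamma}Z^\gamma$, and let
$\mathcal A(y)=\sum_{\nu,\gamma}|a_{\nu\gamma}|\,y^{|\gamma|}$. Choose
$\varepsilon_0$ and $C_0$ so that $\mathcal A(y)\leq C_0y$ for
$0\leq y\leq2^{m+2}\varepsilon_0$. Put
\[
\theta_0=(2^{m+1}eC_0)^{-1},\qquad R_0=2+1/\theta_0,
\]
and use the norms \eqref{eq:nagumo} on $\BB_{R_0}$. Let $[\,\cdot\,]_j$ denote
the coefficient of $\theta^j$ in a formal series in $\theta$. Define
$Z_0=s^{m\Pi}Z^*$ and
\[
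Z_{j+1}(s)=\int_1^s(s/\sigma)^{m\Pi}\sum_\nu\pa_\nu
\Bigl[A_\nu\Bigl(\sum_i\theta^iZ_i(\sigma)\Bigr)-A_\nu(0)\Bigr]_j\,d\sigma .
\]
For $0<s<2$, the matrix in the integral has norm at most $2^m$. Let $y_j$ be the
least constant such that $|Z_j(s)|_j\leq y_j|s-1|^j$ on $(0,2)$. The factor $j+1$
from \eqref{eq:nagumo} is cancelled by the integration, so that
\[
y_0\leq2^m\varepsilon,\qquad
y_{j+1}\leq2^me\Bigl[\mathcal A\Bigl(\sum_i\theta^iy_i\Bigr)\Bigr]_j .
\]
The sums $S_l=\sum_{j\leq l}\theta_0^jy_j$ thus satisfy
$S_{l+1}\leq2^m\varepsilon+2^me\,\theta_0\,\mathcal A(S_l)$. By induction,
$S_l\leq2^{m+1}\varepsilon$ for all $l$.

On $(0,2)\times\BB_2$ we have $|Z_j|\leq\theta_0^jy_j$. Hence $Z=\sum Z_j$
converges there and obeys the stated bound. It solves the integrated form of
\eqref{eq:Z}, because the series for $A_\nu(Z)$ also converge absolutely and
uniformly. Smoothness in $s$ follows from the equation, and reality from the
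construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exp}]
Below, the symbols $O(\cdot)$ refer to $s\to0$. They are uniform on a complex
neighborhood of $z=0$, which is shrunk finitely many times, and they can be
differentiated in $z$ by Cauchy's inequalities.

Since $P_s=O(1)$ and $\pa_s(s^{-m}w)=O(s^{-m})$, there is a holomorphic $P_0$
such that
\begin{equation}\label{eq:first}
Z=(P_0,0)+O(s^\beta)\qquad\text{for }0<\beta<\min(1,m).
\end{equation}
We construct a family of series solutions with this leading term, by a majorant
argument of the kind used for Fuchsian Cauchy problems \cite{BG,KL}. We then
show that $Z$ belongs to the family.

\emph{Step 1: formal solutions.} Let $\chi=1$ if $m$ is an integer, and $\chi=0$
otherwise. Regard $s$ and $\xi$ as independent variables of weights $1$ and $m$.
The weights of monomials form the locally finite set
$\Lambda=\{j+ml:j,l=0,1,\dots\}$. Under the substitution $\xi=\xi(s)$, the
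operator $s\pa_s$ corresponds to
\[
D=s\pa_s+(m\xi+\chi s^m)\pa_\xi .
\]
On polynomials of weight $\mu$ we have $D=\mu+\chi s^m\pa_\xi$, and the last
term is nilpotent.

We seek $\mathcal Z=\sum_{\mu\in\Lambda}\mathcal Z_\mu$, where $\mathcal Z_\mu$
has weight $\mu$ and coefficients holomorphic in $z$, and
$\mathcal Z_0=(P_0,0)$. Let $[\,\cdot\,]_\mu$ now denote the part of weight
$\mu$. The equations are
\begin{equation}\label{eq:rec}
(D-m\Pi)\mathcal Z_\mu=s\sum_\nu\pa_\nu[A_\nu(\mathcal Z)]_{\mu-1}.
\end{equation}
They determine $\mathcal Z_\mu$ for $\mu>0$ from terms of lower weight, except
for the last component $w_m$ of $\mathcal Z_m$. For that component the right
side has weight $m$ and is divisible by $s$. It is therefore zero if $\chi=0$,
and of the form $c(z)s^m$ if $\chi=1$. Given any $b$ holomorphic near $0$, we take
$w_m=b\xi$ in the first case and $w_m=c\xi+bs^m$ in the second. We call the
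resulting series $\mathcal Z^b$.

\emph{Step 2: convergence.} Work on a ball $\BB_r$ on which $P_0$ and $b$ are
bounded. For $g=\sum g_{jl}(z)s^j\xi^l$ of weight $\mu$, put
$\|g\|=\sum2^l|g_{jl}|_\mu$. These norms are submultiplicative, and
$\|s\,\pa_\nu g\|\leq e(\mu+1)\|g\|$. The operator $\chi s^m\pa_\xi$ has norm at
most $\mu/2$ in weight $\mu$. Hence
\[
\|(D-m\Pi)^{-1}\|\leq C/\mu\qquad\text{in every weight }\mu\neq0,m .
\]
Indeed, this follows from a Neumann series if $\mu>4m$, and only finitely many
other weights occur.

Expand $A_\nu$ about $\mathcal Z_0(z)$. The Taylor coefficients of order $l$ have
total size at most $C^{l+1}$, uniformly in $z$. By \eqref{eq:rec}, the sums
$S_l=\sum_{0<\mu\leq l}\theta^\mu\|\mathcal Z_\mu\|$ satisfy $S_0=0$ and
\[
S_{l+1}\leq\theta^m\|\mathcal Z_m\|+\frac{C\theta}{1-CS_l}
\qquad\text{as long as }CS_l<1 .
\]
If $\theta$ is small, it follows that $CS_l\leq\frac12$ for all $l$. Thus
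$\mathcal Z^b$ converges for $|z|<r/2$, $|s|<\theta r/2$ and
$|\xi|<(\theta r/2)^m$. The function $Z^b=\mathcal Z^b(z,s,\xi(s))$ solves
\eqref{eq:Z} and satisfies \eqref{eq:first}. The terms of weight less than $m$ do
not depend on $b$, so that
\begin{equation}\label{eq:b}
Z^b-Z^0=(0,bs^m)+O(s^{m+\gamma})\qquad\text{for some }\gamma>0 .
\end{equation}

\emph{Step 3: identification.} Let $Y=Z-Z^0$. By \eqref{eq:first},
$Y=O(s^\beta)$ for some $\beta>0$ such that $m-\beta$ is not an integer. If
$\beta+1<m$, integrate \eqref{eq:diff} from $0$ for the first $n$ components, and
from a fixed small $s_1>0$ for the last one. This gives $Y=O(s^{\beta+1})$. After
finitely many such steps we have $\beta+1>m$.

Equation \eqref{eq:diff} now shows that the first $n$ components of $Y$ are
$O(s^{\beta+1})$, and that the last one is $b(z)s^m+O(s^{\beta+1})$ with $b$
holomorphic. For this $b$, \eqref{eq:b} shows that $\hat Y=s^{-m}(Z-Z^b)$ tends
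to $0$ uniformly as $s\to0$. Applying \eqref{eq:diff} to $Z-Z^b$, we find
\[
\hat Y(s)=\int_0^s(\sigma/s)^{m(I-\Pi)}\sum_\nu\pa_\nu(Q_\nu\hat Y)(\sigma)
\,d\sigma .
\]
Lemma \ref{lem:unique} gives $Z=Z^b$ for small $s$. If $Z$ is real for real $z$,
so are $P_0$ and $b$, and \eqref{eq:rec} preserves reality.
\end{proof}

\section{Return to the original variables}

We now prove Theorem \ref{th:main} under assumptions (a) and (b).

\emph{Step 1: a solution with an analytic blow-up surface.} Let $v^i$ be given by
Theorem \ref{th:radius}. Apply the Cauchy--Kowalevski theorem to \eqref{eq:v} with
the extended Cauchy data; the majorants can be taken independent of $i$ and of the
base point. We obtain $c\in(0,1)$ and, for large $i$, uniformly bounded
holomorphic solutions $\hat v^i$ on $\{|\tau-1|<c\}\times\BB_{R_0+2}$. By Montel's
theorem and uniqueness, they converge locally uniformly to $\tau$.

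For large $i$, the equation $\hat v^i(\tau,z)=s$ can therefore be solved
holomorphically as $\tau=H^i(s,z)$ on $\{|s-1|<c/2\}\times\BB_{R_0+1}$, and
$H^i\to s$ uniformly. The corresponding solutions $Z^i$ of \eqref{eq:Z} tend to $0$
uniformly on $\{|s-1|\leq c/4\}\times\BB_{R_0}$. They are real for real arguments.

Fix a large $i$. Since the conclusion is invariant under dilations, we may assume
that $v=v^i$. Let $Z=(P,w)$ be given by Theorem \ref{th:forward} with
$Z^*=Z^i(1,\cdot)$. By Lemma \ref{lem:unique} and connectedness, $Z=Z^i$ for real
$s$ with $|s-1|\leq c/4$. Put
\[
H(s,z)=H^i(1,z)+\int_1^sN\bigl(Z(\sigma,z)\bigr)\,d\sigma,\qquad0\leq s\leq2 .
\]
Then $\nabla H=P$, because $P_s=\nabla N$. The quantities $H-s$, $H_s-1$ and
$\nabla H$ are small, and $H(0,\cdot)$ is holomorphic on $\BB_2$. For real $x$ we
can thus invert $\tau=H(s,x)$. By the computation leading to \eqref{eq:Z}, the
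inverse $s=\tilde v(\tau,x)$ is a smooth positive solution of \eqref{eq:v} on
\[
\tilde\Omega=\{x\in B_2,\ H(0,x)<\tau<H(2,x)\}.
\]
It tends to $0$ on the analytic spacelike surface $\tau=H(0,x)$, that is, on the
graph of $\tilde T=t_0-H(0,\cdot)$. It equals $\hat v^i$ near $\tau=1$, so it has
the same Cauchy data as $v$ on some ball $\{1\}\times B_{1+\eta}\subset\Omega$. Let
$\tilde u$ be the corresponding solution of \eqref{eq:u}.

\emph{Step 2: $T=\tilde T$ near $0$.} For a point $\zeta=(\tau,x)$, let
\[
\mathcal C(\zeta)=\{(\tau',x'):\ |x'-x|\leq\tau'-\tau,\ \tau'\leq1\}.
\]
The base of this cone lies in $\{1\}\times B_{1+\eta}$ if $\zeta\in K$, or if
$\zeta$ is close to the origin. If moreover $\zeta\in\Omega\cap\tilde\Omega$, then
$\mathcal C(\zeta)\subset\Omega\cap\tilde\Omega$, and $u=\tilde u$ on
$\mathcal C(\zeta)$ by finite speed of propagation.

Apply this first on the axis $x=0$. If $H(0,0)>0$, then $v$ would vanish at a point
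of $K$. If $H(0,0)<0$, then $v(\tau,0)$ would have a positive limit as $\tau\to0$.
Both contradict (a). Hence $\tilde T(0)=T(0)$.

Now let $x$ be small. If $\tilde T(x)<T(x)$, then $u$ would become singular at the
point of $\Omega$ with $t=\tilde T(x)$, which is impossible. If $\tilde T(x)>T(x)$,
choose $\zeta$ strictly between the two graphs above $x$. The past of the base of
$\mathcal C(\zeta)$ is contained in $\{t<T\}$, and $u=\tilde u$ on
$\mathcal C(\zeta)\cap\Omega$. So $\tilde u$ continues $u$ to the whole past of
$\zeta$, which contradicts the maximality of $\Omega$. Thus $T=\tilde T$ near $0$,
and $v=\tilde v$ near the origin.

\emph{Step 3: the expansion.} We use the identity
\begin{equation}\label{eq:xi}
\xi(\theta s)=\theta^m\bigl(\xi(s)+\chi s^m\ln\theta\bigr),\qquad\theta>0 .
\end{equation}
By Theorem \ref{th:exp}, $d=H(s,x)-H(0,x)=s\,\mathcal N(x,s,\xi(s))$, where
\[
\mathcal N(z,s,\xi)=\int_0^1N\Bigl(\mathcal Z\bigl(z,\theta s,
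\theta^m(\xi+\chi s^m\ln\theta)\bigr)\Bigr)\,d\theta .
\]
Since $\theta^m\ln\theta$ is bounded on $(0,1]$, $\mathcal N$ is holomorphic near
$0$. It has real coefficients, and $\mathcal N(x,0,0)=(1-|\nabla T|^2)^{1/2}$. The
implicit function theorem provides a holomorphic solution $V(z,d,\xi)$ of
\[
V\,\mathcal N\bigl(z,\,dV,\,V^m(\xi+\chi d^m\ln V)\bigr)=1,
\qquad V(z,0,0)=1/\mathcal N(z,0,0).
\]
By \eqref{eq:xi}, $s=d\,V(x,d,\xi(d))$ solves $H(s,x)-H(0,x)=d$. As $H$ is
increasing in $s$, this value of $s$ is $v$, and \eqref{eq:series} follows.

It remains to undo the Lorentz transformation of section 2. An analytic spacelike
surface is an analytic graph in every Lorentz frame. The functions $d$ of two frames
differ by a positive analytic factor, so the form \eqref{eq:series} is preserved, by
\eqref{eq:xi}. The value of $V(x,0,0)$ expresses the invariant relation
$v_t^2-|\nabla v|^2=1$ on the surface. \qed

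\section{Subconformal powers}

In this section $f=|u|^{p-1}u$ and $p$ is subconformal, which means that
\[
\alpha:=\lambda-\tfrac{n+1}2>0 .
\]
In the similarity variables $\sigma=-\ln\tau$, $y=x/\tau\in B_1$, the function
$\phi=\tau^{\lambda-1}u$ satisfies
\begin{equation}\label{eq:sim}
\phi_{\sigma\sigma}+(m-1)\phi_\sigma+2y\cdot\nabla\phi_\sigma
=L\phi-c_0\phi+|\phi|^{p-1}\phi,\qquad c_0=\lambda(\lambda-1).
\end{equation}
Here, with $g=I-y\otimes y$ and $\varpi=(1-|y|^2)^\alpha$,
\[
L=\tr(g\nabla^2)-m\,y\cdot\nabla=\varpi^{-1}\dv(\varpi\,g\nabla).
\]
We write $\Gamma(h,k)=g\nabla h\cdot\nabla k$ and $\Gamma(h)=\Gamma(h,h)$.
Multiplying \eqref{eq:sim} by $\phi_\sigma\varpi$ gives the identity of Antonini and
Merle \cite{AnM}:
\[
\frac d{d\sigma}\int_{B_1}\Bigl(\frac{\phi_\sigma^2+\Gamma(\phi)+c_0\phi^2}2
-\frac{|\phi|^{p+1}}{p+1}\Bigr)\varpi
=-2\alpha\int_{B_1}\frac{\phi_\sigma^2\,\varpi}{1-|y|^2}.
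\]
If $(\phi,\phi_\sigma)$ is bounded in $(H^1\cap L^\infty)\times L^2(B_1)$, then
$\int^\infty\!\int\phi_\sigma^2\varpi<\infty$. In that case, every limit of
translates $\phi(\sigma+\sigma_i,y)$, $\sigma_i\to\infty$, is independent of
$\sigma$.

\begin{proof}[Proof of Theorem \ref{th:ab}]
By (a) and Theorem \ref{th:real}, some sequence $v_{r_i}$, $r_i\to0$, converges
with all derivatives. By the preceding remark, the limit is $\tau h(x/\tau)$, with
$h$ smooth and positive on $\overline{B_1}$. Equation \eqref{eq:v} becomes
\begin{equation}\label{eq:h}
h\,Lh=\tfrac m2\bigl(\Gamma(h)+1-h^2\bigr).
\end{equation}
This is the Yamabe equation on a sphere of real ``dimension'' $m$. We use Obata's
argument \cite{Ob} in the formalism of Bakry and \'Emery \cite{BE}; for a related
uniqueness theorem on hyperbolic space, see \cite{MS}.

Let $S=g^{1/2}(\nabla^2h)g^{1/2}$. Bochner's formula for $L$, which can also be
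checked by direct differentiation, is
\[
\tfrac12L\Gamma(h)-\Gamma(h,Lh)=(m-1)\Gamma(h)+\tfrac1m(Lh)^2
+|S|^2-\tfrac1m(\tr S)^2 .
\]
On the other hand, applying $L$ to \eqref{eq:h} gives
\[
\tfrac12L\Gamma(h)=\tfrac1m\bigl((Lh)^2+2\Gamma(h,Lh)+hL^2h\bigr)+hLh+\Gamma(h).
\]
With $\Theta=Lh+mh$, these two identities combine into
\[
m|S|^2-(\tr S)^2=hL\Theta+(2-m)\Gamma(h,\Theta)
=h^{m-1}\varpi^{-1}\dv\bigl(\varpi\,h^{2-m}g\nabla\Theta\bigr).
\]
Multiply by $h^{1-m}\varpi$ and integrate over $B_1$. The right side contributes
$0$, since $\varpi$ vanishes on the boundary. The left side is at least
$(m-n)|S|^2$, and $m>n$. Hence $S=0$, so that $h=h_0+a\cdot y$ with $h_0>0$. Now
\eqref{eq:h} gives $h_0^2-|a|^2=1$, and the limit is a plane solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:a}]
We use the growth estimate of Merle and Zaag \cite{MZ05}: if $p$ is subconformal and
$x_0$ is non-characteristic, then for large $\sigma$
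\begin{equation}\label{eq:MZ}
C^{-1}\leq\|\phi(\sigma)\|_{H^1(B_1)}+\|\phi_\sigma(\sigma)\|_{L^2(B_1)}\leq C .
\end{equation}

Let $u_j(\tau,x)=2^{j(1-\lambda)}u(2^{-j}\tau,2^{-j}x)$. Define $E_j$ as in section
3, with $u_j$ in place of $U_j$ and $k=1$. Choose $q_1>3$, with $q_1(p-1)\leq6$ if
$n=3$; this is possible because $p<3$ in that case. Let $1/q_1+1/q_2=1/2$, so that
$q_2<6$. By \eqref{eq:MZ}, the Sobolev inequality and the compactness of
$H^1\subset L^{q_2}$, we have on $B_\tau$, for every $\eta>0$,
\[
\|\nabla f(u_j)\|_{L^2}\leq p\,\bigl\||u_j|^{p-1}\bigr\|_{L^{q_1}}
\|\nabla u_j\|_{L^{q_2}}\leq\eta E_j(\tau)+C_\eta .
\]
This replaces \eqref{eq:source}, so \eqref{eq:dyadic} holds. Since $1+\lambda>n/2$,
the $E_j$ are bounded. Thus $(\phi,\phi_\sigma)$ is bounded in $H^2\times H^1(B_1)$,
and $\phi_{\sigma\sigma}$ is bounded in $L^2(B_1)$ by \eqref{eq:sim}.

As $n\leq3$, every sequence of translates of $(\phi,\phi_\sigma)$ with
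$\sigma_i\to\infty$ has a subsequence converging in
$(H^1\cap C(\overline{B_1}))\times L^2$, locally uniformly in $\sigma$. The limit is
$(\phi_*,0)$, where $\phi_*\in H^2(B_1)$ is a stationary solution of \eqref{eq:sim}.
By \eqref{eq:MZ}, $\phi_*\neq0$. By this compactness, (a) follows once we know that
all such limits are positive on $\overline{B_1}$, possibly after replacing $u$ by
$-u$.

In case (iii), this holds by the definition of $\mathcal R_0$. Case (i) reduces to
(iii), because for $n=1$ every non-characteristic point belongs to $\mathcal R_0$
\cite[Corollary 4]{MZ07}.

In case (ii), $\phi_*\geq0$ and $L\phi_*\leq c_0\phi_*$. By the strong maximum
principle, $\phi_*>0$ in $B_1$. On $|y|=1$ we have $L(1-|y|^2)=2(m+1-n)>0$. For
large $k$, the function $\psi=1+k(1-|y|^2)$ therefore satisfies $L\psi\geq c_0\psi$
on some annulus $r\leq|y|\leq1$. Choose $\varepsilon>0$ with
$\varepsilon\psi\leq\phi_*$ on $|y|=r$, and let $\vartheta=\varepsilon\psi-\phi_*$.
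Multiply $L\vartheta\geq c_0\vartheta$ by $\vartheta_+\varpi$ and integrate over the
annulus. There are no boundary terms, and we obtain
\[
\int\bigl(\Gamma(\vartheta_+)+c_0\vartheta_+^2\bigr)\varpi\leq0 .
\]
Hence $\phi_*\geq\varepsilon$ on the annulus, and $\phi_*$ is positive on
$\overline{B_1}$.
\end{proof}

\section{Perspectives}

The first half of the proof of Theorem \ref{th:radius} uses only (a). It shows that
the radius of analyticity of the dyadic rescalings stays bounded below, whatever the
blow-up profile. This could serve in the study of blow-up surfaces near self-similar
profiles other than plane solutions, which our theorems do not cover. It would also
be of interest to describe analytic solutions near characteristic points, where for
$n=1$ the curve has a corner with logarithmic corrections \cite{MZ12b}.

\end{document}
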